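\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\newtheorem{problem}{Problem}

\usepackage{hyperref}

\begin{document}
\title[Translates and invariant subspaces of $L_p(\mathbb{R}^d)$]{Biorthogonal systems of translates and invariant subspaces of~$L_p(\mathbb{R}^d)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $1<p<2$ and every $N\in\mathbb{N}\cup\{\infty\}$, the space $L_p(\mathbb{R}^d)$ has a closed translation invariant subspace that needs exactly $N$ generators. As a consequence, for $1<p<+\infty$, all the invariant subspaces of $L_p(\mathbb{R}^d)$ are spanned by translates of finitely many functions if and only if $p\ge 2$. The proof rests on the construction of infinitely many vectors in $\ell_p(\mathbb{Z})$ whose translates, taken all together, have bounded biorthogonal functionals. The same construction shows that the unilateral shift on $\ell_p$, $1<p<2$, has invariant subspaces of every index. It also shows that, for $p\ne 2$, every infinite matrix with entries in the Fig\`a-Talamanca--Herz algebra $A_p(\mathbb{R}^d)$ has the form $(f_i*g_j)_{i,j}$, with $f_i\in L_p(\mathbb{R}^d)$ and $g_j\in L_{p'}(\mathbb{R}^d)$.
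\end{abstract}

\maketitle

\section{Introduction.}\label{sec-intro}

This article is about the subspaces of $L_p(\mathbb{R}^d)$ that can be spanned by translates of finitely many functions. We write $T_\lambda f=f(\cdot-\lambda)$, and we call a closed subspace $X\subseteq L_p(\mathbb{R}^d)$ \emph{invariant} if $T_\lambda X\subseteq X$ for all $\lambda\in\mathbb{R}^d$. The invariant subspace generated by a set $\mathcal F\subseteq L_p(\mathbb{R}^d)$ is the closed linear span
$$
X(\mathcal F)=\overline{\left[T_\lambda f:\lambda\in\mathbb{R}^d,\ f\in\mathcal F\right]},
$$
and the \emph{rank} of an invariant subspace is the least cardinality of a set that generates it.

Systems of translates have been examined from two points of view. From the first one, the aim is to expand every function in a series of translates, and much is now known. The space $L_p(\mathbb{R})$ has unconditional Schauder frames of translates of one function if $p>2$ \cite{FOSZ}, even with seminormalized coordinate functionals \cite{BC}, and it has none if $p\le 2$ \cite{LT1}. Schauder bases of translates were recently constructed for $2\le p<+\infty$ \cite{FLT}.

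From the second point of view, the aim is to know which subspaces are spanned by such systems. For $1<p\le 2$, Berasategui and Carando \cite{BC} showed that a subspace with an unconditional frame of translates of finitely many functions and seminormalized coordinates must be isomorphic to $\ell_p$. If nothing is required of the expansions, the natural candidates are the invariant subspaces, and one wants to know whether all of them have finite rank. The following results are our starting point.

\begin{theorem}[Wiener; see {\cite[Chapter 9]{Rudin}}]\label{thm-wiener}
The invariant subspaces of the complex space $L_2(\mathbb{R}^d)$ are the spaces $\{h:\widehat h=0 \text{ a.e.\ outside } E\}$, with $E\subseteq\mathbb{R}^d$ measurable. In particular, all of them have rank at most one.
\end{theorem}

\begin{theorem}\cite{Atzmon1}
The space $L_1(\mathbb{R}^d)$ has an invariant subspace of infinite rank.
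\end{theorem}

\begin{theorem}\cite{Atzmon2}
If $1<p<\frac43$, then $L_p(\mathbb{R}^d)$ has an invariant subspace that is not generated by a single function.
\end{theorem}

For $1<p<2$, the zeros of $\widehat f$ do not even determine whether $X(f)=L_p(\mathbb{R})$ \cite{LevOlevskii}, so no description like that of Theorem~\ref{thm-wiener} is available. To the best of our knowledge, the range not covered by Atzmon's theorem has remained open since 1973.

\begin{problem}\label{problem-rank}
Let $\frac43\le p<2$. Is every invariant subspace of $L_p(\mathbb{R}^d)$ generated by one function, or at least by finitely many?
\end{problem}

There is a parallel problem for one-sided translates. Let $U$ be the unilateral shift on $\ell_p(\mathbb{N}_0)$, where $\mathbb{N}_0=\mathbb{N}\cup\{0\}$. The \emph{index} of a closed $U$-invariant subspace $M$ is $\dim(M/UM)$. For $p=2$, it follows from Beurling's theorem that every nonzero invariant subspace has index one. Abakumov and Borichev proved that this fails for larger exponents.

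\begin{theorem}\cite{AB}
If $2<p<+\infty$, the shift on $\ell_p(\mathbb{N}_0)$ has invariant subspaces of every index $N\in\mathbb{N}\cup\{\infty\}$.
\end{theorem}

For $p<2$, the space $\ell_p(\mathbb{N}_0)$ is contained in the Hardy space $H^2$, and the corresponding question has also been open, as far as we know (see \cite{AB,CMR} for background).

\begin{problem}\label{problem-index}
Let $1<p<2$. Does every nonzero invariant subspace of the shift on $\ell_p(\mathbb{N}_0)$ have index one?
\end{problem}

We show that both problems have a negative answer for every $p$ in the stated ranges. Both answers come from one fact, which is false for $p=1$ and for $p=2$: if $1<p<2$, there are $f_1,f_2,\ldots\in\ell_p(\mathbb{N}_0)$ and $g_1,g_2,\ldots\in\ell_{p'}(\mathbb{Z})$ such that $f_k*g_k$ is the unit mass at the origin and $f_k*g_l=0$ for $k\ne l$.

In Section~\ref{sec-prelim}, we fix the notation and prove the estimate on which the construction depends. In Section~\ref{sec-general}, we build these biorthogonal systems (Theorem~\ref{thm-core}), in such a way that they behave like the unit vector basis of $\ell_p$ on coefficient vectors with few nonzero entries. The main results are in Section~\ref{sec-main}. In Section~\ref{sec-small}, we prove that for $1<p<2$ the space $L_p(\mathbb{R}^d)$ has invariant subspaces of every finite rank and of infinite rank (Theorem~\ref{thm-rank}). In Section~\ref{sec-large}, we check by known methods that the rank is at most one when $2\le p<+\infty$, so the threshold is exactly $p=2$. In Section~\ref{sec-shift}, we obtain invariant subspaces of every index in $\ell_p(\mathbb{N}_0)$ for $1<p<2$. Moreover, the lattice of invariant subspaces of the shift contains that of every bounded operator on $\ell_p$ (Theorem~\ref{thm-shift}). In Section~\ref{sec-fact}, we solve arbitrary systems of equations $f_i*g_j=u_{ij}$ with data in $A_p(\mathbb{R}^d)$, for every $1<p<+\infty$ other than $2$ (Theorem~\ref{thm-fact}).

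\section{Preliminaries.}\label{sec-prelim}

The scalar field $\mathbb{K}$ is $\mathbb{R}$ or $\mathbb{C}$, and $\frac1p+\frac1{p'}=1$. We write $|E|$ for the cardinality of a finite set $E$, $1_E$ for the indicator function of a set $E$, and $\delta_{kl}$ for the Kronecker symbol. For $n\in\mathbb{Z}$ we put $e_n=1_{\{n\}}$, so that convolution with $e_n$ is translation by $n$. We regard $\ell_p(\mathbb{N}_0)$ as a subspace of $\ell_p(\mathbb{Z})$. By H\"older's inequality, convolution is a bounded bilinear map from $\ell_p(\mathbb{Z})\times\ell_{p'}(\mathbb{Z})$ into $\ell_\infty(\mathbb{Z})$. The space of real, finitely supported functions on $\mathbb{Z}$ is denoted by $c_{00}$.

\emph{In this section and in the next one, $p$ is a fixed number with $1<p<2$.}

For $u\in c_{00}$, we set
$$
\|u\|_A=\inf\Big\{\sum_{i=1}^n\|x_i\|_p\|y_i\|_{p'}:\ u=\sum_{i=1}^n x_i*y_i,\ \ x_i,y_i\in c_{00},\ n\in\mathbb{N}\Big\}.
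$$
This is the norm introduced by Fig\`a-Talamanca \cite{FT}, computed with finite representations. We only need the triangle inequality and the following estimates, which are immediate from the definition. For $u,w,x,y\in c_{00}$,
\begin{gather}
\|u\|_\infty\le\|u\|_A\le\|u\|_{p'}\le\|u\|_p,\label{eq-A1}\\
\|x*y\|_A\le\|x\|_p\|y\|_{p'},\qquad \|w*u\|_A\le\|w\|_1\|u\|_A.\label{eq-A2}
\end{gather}

The next lemma says that $e_0$ is close, in the norm $\|\cdot\|_A$, to an average of autocorrelations of arithmetic progressions. What matters is that the number of progressions needed does not depend on their length. By duality, this is a regularity property of the Fourier multipliers of $\ell_p(\mathbb{Z})$, and as such it is related to the results of Lebedev and Olevskii \cite{LebedevOlevskii}. We give a direct proof.

\begin{lemma}\label{lem-key}
There is a constant $C_p$ with the following property. Let $S,L\in\mathbb{N}$, and let $I_s=\{jL^{s-1}:1\le j\le L\}$ for $1\le s\le S$. Then
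$$
\Big\|\frac1{SL}\sum_{s=1}^S 1_{I_s}*1_{-I_s}-e_0\Big\|_A\le \frac{C_p}{\sqrt S}.
$$
\end{lemma}

\begin{proof}
Let $\xi$ be a random variable that equals $2t$ with probability $\frac13$ and $-t$ with probability $\frac23$, where $t>0$ is chosen so that $\mathbb{E}|\xi|^p=1$. Let $\zeta=|\xi|^{p-1}\sgn\xi$. Then
$$
\mathbb{E}\,\xi=0,\qquad \mathbb{E}\,\xi\zeta=\mathbb{E}|\zeta|^{p'}=1,\qquad \kappa:=\mathbb{E}\,\zeta=\tfrac13\,t^{p-1}(2^{p-1}-2)\ne0,
$$
the last relation because $p\ne2$.

Take independent copies $(\xi_s(n),\zeta_s(n))$ of the pair $(\xi,\zeta)$, for $1\le s\le S$ and $n\in I_s$, on a finite probability space. Put $\xi_s(n)=\zeta_s(n)=0$ for $n\notin I_s$, and define random elements of $c_{00}$ by
$$
x_s=L^{-\frac1p}\xi_s,\qquad z_s=L^{-\frac1p}\left(\kappa^{-1}1_{I_s}-\xi_s\right),\qquad y_s(n)=L^{-\frac1{p'}}\zeta_s(-n).
$$
For $n,n'\in I_s$ we have $\mathbb{E}\,\xi_s(n)\zeta_s(n')=\delta_{nn'}$. Therefore,
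$$
\mathbb{E}(x_s*y_s)=e_0,\qquad \mathbb{E}(z_s*y_s)=\frac1L\,1_{I_s}*1_{-I_s}-e_0.
$$
Now let
$$
x=\sum_{s=1}^S x_1*\cdots*x_{s-1}*z_s*x_{s+1}*\cdots*x_S,\qquad y=y_1*\cdots*y_S.
$$
The triples $(x_s,y_s,z_s)$ are independent, so
\begin{equation}\label{eq-mean}
\mathbb{E}(x*y)=\sum_{s=1}^S\Big(\frac1L\,1_{I_s}*1_{-I_s}-e_0\Big).
\end{equation}

It remains to estimate $x$ and $y$. The $L^S$ sums $n_1+\dots+n_S$ with $n_s\in I_s$ are all different, by the uniqueness of expansions in base $L$. Hence $\mathbb{E}\|y\|_{p'}^{p'}=1$, and
$$
x(n_1+\dots+n_S)=L^{-\frac Sp}\prod_{s=1}^S\xi_s(n_s)\cdot\sum_{s=1}^S\Big(\frac1{\kappa\,\xi_s(n_s)}-1\Big).
$$
Thus, if $\xi^{(1)},\dots,\xi^{(S)}$ are independent copies of $\xi$ and $Y_s=(\kappa\,\xi^{(s)})^{-1}-1$, then
$$
\mathbb{E}\|x\|_p^p=\mathbb{E}\Big(\big|\xi^{(1)}\cdots\xi^{(S)}\big|^p\,\Big|\sum_{s=1}^SY_s\Big|^p\Big).
$$
With respect to the probability measure with density $|\xi^{(1)}\cdots\xi^{(S)}|^p$, the variables $Y_s$ are independent and bounded by a constant $C_p$. Their mean is
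$$
\mathbb{E}\Big(\frac{|\xi|^p}{\kappa\,\xi}\Big)-1=\frac{\mathbb{E}\,\zeta}{\kappa}-1=0.
$$
So the $L_2$ norm of their sum is at most $C_p\sqrt S$ and, since $p<2$, we get $\mathbb{E}\|x\|_p^p\le(C_p\sqrt S)^p$. By \eqref{eq-A2} and H\"older's inequality,
$$
\|\mathbb{E}(x*y)\|_A\le\mathbb{E}\big(\|x\|_p\|y\|_{p'}\big)\le C_p\sqrt S.
$$
Dividing \eqref{eq-mean} by $S$ gives the result.
\end{proof}

\section{Biorthogonal systems of translates: definitions and general results.}\label{sec-general}

We solve the equations $f_k*g_l=\delta_{kl}e_0$ by successive corrections. The scheme is modeled on the method of S.~Brown \cite{Brown}, in the form that Apostol, Bercovici, Foias and Pearcy \cite{ABFP} applied to the Bergman shift. It requires correcting terms that almost do not interact with the vectors already constructed. In our setting, the old vectors have to be modified slightly to make room for such terms. This is the role of $\gamma$ in the following definition.

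\begin{definition}\label{def-block}
Let $0<\theta<1$, let $\Omega\subset\mathbb{N}$ be a finite nonempty set, and let $\gamma\in c_{00}$ be supported in $\mathbb{N}_0$. Put
$$
a=|\Omega|^{-\frac1p}1_\Omega,\qquad b=|\Omega|^{-\frac1{p'}}1_{-\Omega}.
$$
We say that $(a,b,\gamma)$ is a \emph{$\theta$-block} if
$$
\|a*b-e_0\|_A\le\theta,\qquad \|a\|_{p'}\le\theta,\qquad \|\gamma-e_0\|_p\le\theta,\qquad \|\gamma*b\|_{p'}\le\theta.
$$
\end{definition}

In the next proof we combine Lemma~\ref{lem-key} with two known devices. A product like our $\gamma$ is used in \cite[Section~3]{LT2}, and the use of translates with distinct differences comes from the proof of \cite[Theorem~3.2]{FOSZ}.

\begin{proposition}\label{prop-block}
For every $0<\theta<1$ there is a $\theta$-block.
\end{proposition}

\begin{proof}
Choose positive integers $S$, $n$ and $L$, in this order, so that
$$
\frac{C_p}{\sqrt S}\le\frac\theta2,\qquad 2^Sn^{-\frac1{p'}}\le\theta,\qquad 2^SS\Big(\frac{2n}L\Big)^{\frac1{p'}}\le\theta.
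$$
Let $I_1,\dots,I_S$ be as in Lemma~\ref{lem-key}, and define
$$
v_s=\frac1n\sum_{j=1}^ne_{jL^{s-1}},\qquad \gamma=(e_0-v_1)*\cdots*(e_0-v_S).
$$
We have $\|v_s\|_1=1$ and $\|v_s\|_p=n^{-1/p'}$. Expanding the product, we get $\|\gamma-e_0\|_p\le2^Sn^{-1/p'}\le\theta$.

Let $R$ be a multiple of $S$, to be chosen below. For $1\le t\le R$, let $s(t)\in\{1,\dots,S\}$ be congruent to $t$ modulo $S$, and put
$$
J_t=2^tL^S+I_{s(t)},\qquad \Omega=\bigcup_{t=1}^RJ_t.
$$
Since $I_s\subseteq[1,L^S]$, the sets $J_t$ are pairwise disjoint and $|\Omega|=RL$. With $a$ and $b$ as in Definition~\ref{def-block},
$$
a*b=\frac1{SL}\sum_{s=1}^S1_{I_s}*1_{-I_s}+\frac1{RL}\sum_{t\ne t'}1_{J_t}*1_{-J_{t'}}.
$$
The function $1_{J_t}*1_{-J_{t'}}$ has $\ell_1$ norm $L^2$, and it is supported in the open interval with center $(2^t-2^{t'})L^S$ and radius $L^S$. The numbers $2^t-2^{t'}$ with $t\ne t'$ are distinct even integers, so these intervals are pairwise disjoint. By Lemma~\ref{lem-key} and \eqref{eq-A1},
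$$
\|a*b-e_0\|_A\le\frac\theta2+L\,R^{\frac2{p'}-1}.
$$
Also, $\|a\|_{p'}=(RL)^{\frac1{p'}-\frac1p}$. As $p'>2>p$, we can take $R$ so large that both norms are at most $\theta$.

Finally, write $b=b_1+\dots+b_S$, where $b_s$ is the restriction of $b$ to the union of the sets $-J_t$ with $s(t)=s$. Each of these sets is an arithmetic progression with difference $L^{s-1}$. Hence, for $1\le j\le n$, the function $b_s-e_{jL^{s-1}}*b_s$ has at most $2nR$ nonzero values, all of modulus $(RL)^{-1/p'}$. It follows that $\|(e_0-v_s)*b_s\|_{p'}\le(2n/L)^{1/p'}$. The other factors of $\gamma$ have $\ell_1$ norm $2$, so
$$
\|\gamma*b\|_{p'}\le 2^{S-1}S\Big(\frac{2n}L\Big)^{\frac1{p'}}\le\theta.\qedhere
$$
\end{proof}

The translates of $a$ are almost disjoint, and so are those of $b$. We use this in the following form.

\begin{lemma}\label{lem-disjoint}
Let $(a,b,\gamma)$ be a $\theta$-block, and let $w,x:\mathbb{Z}\to\mathbb{K}$ be such that $|\supp w|+|\supp x|\le M$. Then
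\begin{align*}
\|w+x*a\|_p&\le\big(\|w\|_p^p+\|x\|_p^p\big)^{\frac1p}+(M\theta)^{\frac1p}\|x\|_1,\\
\|w+x*b\|_{p'}&\le\big(\|w\|_{p'}^{p'}+\|x\|_{p'}^{p'}\big)^{\frac1{p'}}+(M\theta)^{\frac1{p'}}\|x\|_1.
\end{align*}
\end{lemma}

\begin{proof}
For $n\ne0$, \eqref{eq-A1} gives $|\Omega\cap(\Omega+n)|=|\Omega|\,(a*b)(n)\le\theta|\Omega|$. We also have $1\le\theta|\Omega|$, because $|\Omega|^{-1}\le\|a\|_{p'}\le\theta$.

For each $n\in\supp x$, remove from $\Omega+n$ the points that belong to $\supp w$, or to $\Omega+n'$ for some other $n'\in\supp x$. At most $M\theta|\Omega|$ points are removed, so $e_n*a$ changes by at most $(M\theta)^{1/p}$ in $\ell_p$ norm. The resulting functions have norm at most one, and their supports are disjoint from one another and from $\supp w$. This proves the first inequality. The second one is proved in the same way, with $-\Omega$ and $p'$ in place of $\Omega$ and $p$.
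\end{proof}

By a \emph{finite system} we mean a family $\{f_k,g_k\}_{1\le k\le K}\subset c_{00}\times c_{00}$ in which every $f_k$ is supported in $\mathbb{N}_0$. Its \emph{defect} is the number
$$
\sum_{k,l=1}^K\|\delta_{kl}e_0-f_k*g_l\|_A.
$$
A block allows us to change one entry of the matrix $(f_k*g_l)_{k,l}$, with an arbitrarily small effect on the others.

\begin{lemma}\label{lem-step}
Let $\{f_k,g_k\}_{1\le k\le K}$ be a finite system, let $1\le i,j\le K$, and let $x,y\in c_{00}$ with $x$ supported in $\mathbb{N}_0$. Let $H$ be an upper bound for the $\ell_1$ norms of $x$, $y$ and all the $f_k$ and $g_k$. Given a $\theta$-block $(a,b,\gamma)$, define a new finite system by
$$
\widetilde f_k=\gamma*f_k+\delta_{ki}\,x*a,\qquad \widetilde g_l=g_l+\delta_{lj}\,y*b.
$$
Then, for all $1\le k,l\le K$, we have $\|\gamma*f_k-f_k\|_p\le H\theta$ and
$$
\big\|\widetilde f_k*\widetilde g_l-f_k*g_l-\delta_{ki}\delta_{lj}\,x*y\big\|_A\le4H^2\theta.
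$$
\end{lemma}

\begin{proof}
The first estimate is Young's inequality. The function in the second one equals
$$
(\gamma-e_0)*f_k*g_l+\delta_{lj}\,(\gamma*b)*f_k*y+\delta_{ki}\,a*x*g_l+\delta_{ki}\delta_{lj}\,(a*b-e_0)*x*y.
$$
By \eqref{eq-A1}, each of the functions $\gamma-e_0$, $\gamma*b$, $a$ and $a*b-e_0$ has norm $\|\cdot\|_A$ at most $\theta$. Now apply \eqref{eq-A2}.
\end{proof}

\begin{lemma}\label{lem-correct}
Let $\{f_k,g_k\}_{1\le k\le K}$ be a finite system with defect less than $\tau$, and let $\eta>0$. There is a finite system $\{\widetilde f_k,\widetilde g_k\}_{1\le k\le K}$ with defect less than $\eta$ such that
$$
\|\widetilde f_k-f_k\|_p^p<\tau,\qquad \|\widetilde g_k-g_k\|_{p'}^{p'}<\tau\qquad\text{for } 1\le k\le K.
$$
\end{lemma}

\begin{proof}
By the definition of $\|\cdot\|_A$, there are finitely many nonzero $x_\nu,y_\nu\in c_{00}$, and indices $i_\nu,j_\nu$, such that
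\begin{equation}\label{eq-errors}
\delta_{kl}e_0-f_k*g_l=\sum_{\nu:\,(i_\nu,j_\nu)=(k,l)}x_\nu*y_\nu\qquad\text{for } 1\le k,l\le K,
\end{equation}
and such that the numbers $t_\nu=\|x_\nu\|_p\|y_\nu\|_{p'}$ satisfy $\sum_\nu t_\nu<\tau$. We may multiply $x_\nu$ and $y_\nu$ by reciprocal scalars, and translate them in opposite directions. So we can assume that $\|x_\nu\|_p^p=\|y_\nu\|_{p'}^{p'}=t_\nu$ and that $x_\nu$ is supported in $\mathbb{N}_0$.

Fix $\sigma>0$. We apply Lemma~\ref{lem-step} once for each $\nu$, with the data $i_\nu,j_\nu,x_\nu,y_\nu$, to the system produced by the previous application. Call the successive systems $\{f_k^{\nu},g_k^{\nu}\}$, starting from $f_k^0=f_k$ and $g_k^0=g_k$. The block used at step $\nu$ is chosen when $\{f_k^{\nu-1},g_k^{\nu-1}\}$ is already known. We use Lemma~\ref{lem-step}, and Lemma~\ref{lem-disjoint} with $w=f_k^{\nu-1}-f_k$ or $w=g_k^{\nu-1}-g_k$. If the parameter $\theta$ of the block is small enough, they give, for all $k$ and $l$,
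\begin{gather*}
\|f_k^{\nu}-f_k\|_p^p\le\|f_k^{\nu-1}-f_k\|_p^p+t_\nu+\sigma,\\
\|g_k^{\nu}-g_k\|_{p'}^{p'}\le\|g_k^{\nu-1}-g_k\|_{p'}^{p'}+t_\nu+\sigma,\\
\big\|f_k^{\nu}*g_l^{\nu}-f_k^{\nu-1}*g_l^{\nu-1}-\delta_{ki_\nu}\delta_{lj_\nu}\,x_\nu*y_\nu\big\|_A\le\sigma.
\end{gather*}
The number of steps does not depend on $\sigma$. Summing over $\nu$ and using \eqref{eq-errors}, we see that the last system has the required properties when $\sigma$ is small.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{thm-core}
Let $1<p<2$, $0<\epsilon\le1$, and let $\{m_k\}_{k\in\mathbb{N}}\subseteq\mathbb{N}$. There are real-valued functions $\{f_k\}_{k\in\mathbb{N}}\subset\ell_p(\mathbb{N}_0)$ and $\{g_k\}_{k\in\mathbb{N}}\subset\ell_{p'}(\mathbb{Z})$ for which the following hold.
\begin{enumerate}[label=\rm{(\alph*)}]
\item\label{core-a} $f_k*g_l=\delta_{kl}e_0$ for all $k,l\in\mathbb{N}$.
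\item\label{core-b} If $c_1,\dots,c_K:\mathbb{Z}\to\mathbb{K}$ satisfy $|\supp c_k|\le m_k$ for each $k$, then
\begin{align*}
\Big\|\sum_{k=1}^Kc_k*f_k\Big\|_p&\le(1+\epsilon)\Big(\sum_{k=1}^K\|c_k\|_p^p\Big)^{\frac1p},\\
\Big\|\sum_{k=1}^Kc_k*g_k\Big\|_{p'}&\le(1+\epsilon)\Big(\sum_{k=1}^K\|c_k\|_{p'}^{p'}\Big)^{\frac1{p'}}.
\end{align*}
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $\eta_k>0$ with $2\sum_km_k\eta_k\le\epsilon$, and then $0<\tau_K<1$ such that
$$
2\sum_{K>k}\tau_K^{1/p'}\le\eta_k\qquad\text{for all } k\in\mathbb{N}.
$$
At stage $K$ we construct a finite system of $K$ pairs with defect less than $\tau_{K+1}$. Its last pair will be $(a_K,b_K)$, for some $\theta_K$-block $(a_K,b_K,\gamma_K)$. We begin with the empty system, whose defect is zero.

Suppose that we have $K-1$ pairs with defect less than $\tau_K$. By Lemma~\ref{lem-correct}, we can make the defect less than $\tau_{K+1}/2$, moving each vector by at most $\tau_K^{1/p'}$ in its norm. We append the pair $(0,0)$ and apply Lemma~\ref{lem-step} with $i=j=K$, $x=y=e_0$ and a $\theta_K$-block $(a_K,b_K,\gamma_K)$. The last pair becomes $(a_K,b_K)$. We take $\theta_K$ so small that the other vectors move by at most $\tau_K^{1/p'}$, the new defect is less than $\tau_{K+1}$, and
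\begin{equation}\label{eq-MK}
(M_K\theta_K)^{\frac1{p'}}\le\eta_K,\qquad\text{where } M_K=m_K+\sum_{k<K}m_k|\supp a_k|.
\end{equation}
This completes stage $K$.

For each $k$, the $k$-th pair converges in $\ell_p(\mathbb{N}_0)\times\ell_{p'}(\mathbb{Z})$ as $K\to\infty$. Its limit $(f_k,g_k)$ satisfies
\begin{equation}\label{eq-close}
\|f_k-a_k\|_p\le\eta_k,\qquad\|g_k-b_k\|_{p'}\le\eta_k.
\end{equation}
The defects tend to zero, so \ref{core-a} follows from \eqref{eq-A1} and the continuity of convolution.

To prove \ref{core-b}, we apply Lemma~\ref{lem-disjoint} for $k=1,\dots,K$, with $w=\sum_{l<k}c_l*a_l$, $x=c_k$ and $M=M_k$. By \eqref{eq-MK}, we have $(M_k\theta_k)^{1/p}\le(M_k\theta_k)^{1/p'}\le\eta_k$. Induction gives
$$
\Big\|\sum_{k=1}^Kc_k*a_k\Big\|_p\le\Big(\sum_{k=1}^K\|c_k\|_p^p\Big)^{\frac1p}+\sum_{k=1}^K\eta_k\|c_k\|_1.
$$
By \eqref{eq-close}, replacing $a_k$ by $f_k$ adds at most $\sum_k\eta_k\|c_k\|_1$ to the left-hand side. Since $\|c_k\|_1\le m_k\|c_k\|_p$ and $2\sum_km_k\eta_k\le\epsilon$, the first inequality follows. The same argument, with $b_k$ and $p'$, gives the second one.
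\end{proof}

By \ref{core-a}, the functionals $h\mapsto(h*g_k)(n)$ are biorthogonal to the translates $e_n*f_k$, for $n\in\mathbb{Z}$ and $k\in\mathbb{N}$.

\begin{remark}\label{rem-endpoints}
For $p=1$ and for $p=2$, not even two pairs can satisfy \ref{core-a}. If $f_1\in\ell_1(\mathbb{Z})$, then $f_2=f_2*(f_1*g_1)=f_1*(f_2*g_1)=0$. If $p=2$, then $\widehat f_1\widehat g_1=1$ and $\widehat f_2\widehat g_1=0$ almost everywhere, and again $f_2=0$.
\end{remark}

Biorthogonality controls the coefficients of a linear combination in the supremum norm. To count generators we need to control them in $\ell_2$, and we achieve this by using all the sizes $m_k$ at once.

\begin{corollary}\label{cor-lower}
Let $1<p<2$. There are real-valued functions $\{F_j\}_{j\in\mathbb{N}}\subset\ell_p(\mathbb{N}_0)$ with the following property. For every $q>p$ there is $C_{p,q}>0$ such that
\begin{equation}\label{eq-lower}
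\max_{1\le j\le K}\|c_j\|_q\le C_{p,q}\Big\|\sum_{i=1}^Kc_i*F_i\Big\|_p
\end{equation}
for every $K\in\mathbb{N}$ and all finitely supported $c_1,\dots,c_K:\mathbb{Z}\to\mathbb{K}$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm-core} with $\epsilon=1$, indexing the system by the pairs $(j,s)\in\mathbb{N}\times\mathbb{N}$, and with $m_{j,s}=2^{2^s}$. Define
$$
F_j=\sum_{s=1}^\infty2^{-s}f_{j,s}.
$$
Let $h=\sum_ic_i*F_i$, and fix $j\le K$. By \ref{core-a}, $h*g_{j,s}=2^{-s}c_j$ for every $s$. If $|\supp y|\le2^{2^s}$, then \ref{core-b} gives
$$
|(c_j*y)(0)|=2^s\big|\big(h*(y*g_{j,s})\big)(0)\big|\le2^{s+1}\|h\|_p\|y\|_{p'}.
$$
By duality, $\|1_E\,c_j\|_p\le2^{s+1}\|h\|_p$ whenever $|E|\le2^{2^s}$. Given $n\in\mathbb{N}$, the least $s\in\mathbb{N}$ with $n\le2^{2^s}$ satisfies $2^s\le2\log_2(n+1)$. Hence, the $n$-th term of the decreasing rearrangement of $|c_j|$ is at most
$$
4\,n^{-\frac1p}\log_2(n+1)\,\|h\|_p.
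$$
This sequence is $q$-summable for every $q>p$.
\end{proof}

\section{Invariant subspaces.}\label{sec-main}

To pass from $\mathbb{Z}$ to $\mathbb{R}^d$, let $v=(1,0,\dots,0)$ and $\Sigma=[0,1)\times\mathbb{R}^{d-1}$. For a function $h$ on $\mathbb{R}^d$ and $x\in\Sigma$, let $h^x$ be the function on $\mathbb{Z}$ given by $h^x(n)=h(x+nv)$. If $c$ is a function on $\mathbb{Z}$ and $\psi$ is a compactly supported function on $\mathbb{R}^d$, we write
$$
c\star\psi=\sum_{n\in\mathbb{Z}}c(n)\,T_{nv}\psi,
$$
which is a locally finite sum. For $1\le r<+\infty$ we have
\begin{equation}\label{eq-fibers}
(c\star\psi)^x=c*\psi^x,\qquad\|h\|_r^r=\int_\Sigma\|h^x\|_r^r\,dx.
\end{equation}
Note that $|\supp\psi^x|$ is bounded by a number that does not depend on $x$. In particular, $c\star\psi\in L_r(\mathbb{R}^d)$ if $c\in\ell_r(\mathbb{Z})$ and $\psi\in L_r(\mathbb{R}^d)$.

\subsection{The case $1<p<2$.}\label{sec-small}

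The following theorem answers Problem~\ref{problem-rank}.

\begin{theorem}\label{thm-rank}
Let $1<p<2$ and $d\in\mathbb{N}$. There are real-valued functions $\{\Phi_j\}_{j\in\mathbb{N}}\subset L_p(\mathbb{R}^d)$ such that $X_N=X(\Phi_1,\dots,\Phi_N)$ has rank $N$ for every $N\in\mathbb{N}$, and $X_\infty=X(\Phi_1,\Phi_2,\dots)$ has infinite rank.
\end{theorem}

\begin{proof}
Let $Q=[0,1)^d$, $\varphi=1_Q$, and $\Phi_j=F_j\star\varphi$, with $\{F_j\}_{j\in\mathbb{N}}$ as in Corollary~\ref{cor-lower}. We first claim that every bounded, measurable and compactly supported function $\psi$ satisfies
\begin{equation}\label{eq-mixed}
\|\varphi*\psi\|_2\le2^d\Big(\int_\Sigma\|\psi^x\|_2^p\,dx\Big)^{\frac1p}.
\end{equation}
Indeed, let $z\in\mathbb{Z}^d$. On $Q+z$, the function $|\varphi*\psi|$ is bounded by the integral of $|\psi|$ over $z+[-1,1)^d$, which is a union of $2^d$ integer translates of $Q$. Therefore,
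$$
\|\varphi*\psi\|_2\le2^d\Big(\sum_{z\in\mathbb{Z}^d}\|1_{Q+z}\,\psi\|_p^2\Big)^{\frac12}\le2^d\Big(\sum_{n\in\mathbb{Z}}\Big(\int_\Sigma|\psi^x(n)|^p\,dx\Big)^{\frac2p}\Big)^{\frac12},
$$
where in the last step we grouped the cubes contained in $\Sigma+nv$ and used that $p<2$. Minkowski's integral inequality in $\ell_{2/p}$ now gives \eqref{eq-mixed}.

A linear combination of translates of the $\Phi_j$ is a finite sum $h=\sum_iF_i\star\psi_i$, where each $\psi_i$ is a linear combination of translates of $\varphi$. By \eqref{eq-fibers} and \eqref{eq-lower}, we have $\|\psi_j^x\|_2\le C_{p,2}\|h^x\|_p$ for all $j$ and all $x\in\Sigma$. Together with \eqref{eq-mixed}, this yields
$$
\|\varphi*\psi_j\|_2\le2^dC_{p,2}\|h\|_p.
$$
Hence, the map $h\mapsto\varphi*\psi_j$ is well defined, and it extends to a bounded linear operator $\Psi_j:X_\infty\to L_2(\mathbb{R}^d)$. This operator commutes with translations, and $\Psi_j\Phi_i=\delta_{ij}\,\varphi*\varphi$.

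Fix $N\in\mathbb{N}$, and suppose that $h_1,\dots,h_r\in X_\infty$ generate an invariant subspace that contains $\Phi_1,\dots,\Phi_N$. It suffices to show that $r\ge N$. For $h\in X_\infty$ and almost every $\omega\in\mathbb{R}^d$, put
$$
V_h(\omega)=\big(\widehat{\Psi_1h}(\omega),\dots,\widehat{\Psi_Nh}(\omega)\big)\in\mathbb{C}^N,
$$
and let $W(\omega)$ be the complex span of $V_{h_1}(\omega),\dots,V_{h_r}(\omega)$. Consider the subspace
$$
Y=\{h\in X_\infty:V_h(\omega)\in W(\omega)\text{ for almost every }\omega\}.
$$
It is closed, because a convergent sequence in $L_2$ has a subsequence that converges almost everywhere. It is invariant, because a translation multiplies $V_h(\omega)$ by a scalar. As $Y$ contains $h_1,\dots,h_r$, it contains $\Phi_1,\dots,\Phi_N$. But $V_{\Phi_j}(\omega)$ is $\widehat\varphi(\omega)^2$ times the $j$-th unit vector of $\mathbb{C}^N$, and $\widehat\varphi\ne0$ almost everywhere. Thus, $W(\omega)=\mathbb{C}^N$ almost everywhere, and $r\ge N$.
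\end{proof}

If a sequence of translates of finitely many functions spans a dense subspace of an invariant subspace, these functions generate it. So we get the following.

\begin{corollary}
For $1<p<2$, there is an invariant subspace of $L_p(\mathbb{R}^d)$ that is not the closed span of any sequence of translates of finitely many functions. In particular, it has no Schauder basis and no Schauder frame of this form.
\end{corollary}

\begin{remark}
The rank is not reflected in the zeros of the Fourier transforms. Each $F_j$ is a nonzero element of $\ell_2(\mathbb{N}_0)$, so its Fourier series is nonzero almost everywhere. Hence $\Phi_j\in L_2(\mathbb{R}^d)$ and $\widehat\Phi_j\ne0$ almost everywhere. By Theorem~\ref{thm-wiener}, every single $\Phi_j$ generates the whole of $L_2(\mathbb{R}^d)$.
\end{remark}

\subsection{The case $2\le p<+\infty$.}\label{sec-large}

In this range one generator is always enough. For $p>2$, this is a routine consequence of the ideas in \cite{AO} and \cite[Theorem~3.2]{FOSZ}. We include the argument for completeness.

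\begin{proposition}\label{prop-large}
If $2\le p<+\infty$, every invariant subspace $X$ of $L_p(\mathbb{R}^d)$ has rank at most one.
\end{proposition}

\begin{proof}
For $p=2$, let $E$ be the set given by Theorem~\ref{thm-wiener}, and take the function whose Fourier transform is $1_E(\omega)e^{-|\omega|^2}$. In the real case, we apply this to the complexification of $X$. Then $E$ is symmetric, so the generator is real.

Let $p>2$. For $h\in X$ and $\epsilon>0$, the set $\{f\in X:\dist(h,X(f))<\epsilon\}$ is open in $X$. By separability and Baire's theorem, it is enough to prove that it is dense. Given $f\in X$, $\delta>0$ and $n,L\in\mathbb{N}$, let $\lambda_j=2^jLv$ and $u=\delta n^{-1/p}\sum_{j=1}^nT_{-\lambda_j}h\in X$. Then
$$
\frac1{\delta n^{1/p'}}\sum_{i=1}^nT_{\lambda_i}(f+u)-h=\frac1{\delta n^{1/p'}}\sum_{i=1}^nT_{\lambda_i}f+\frac1n\sum_{i\ne j}T_{\lambda_i-\lambda_j}h.
$$
As $L\to\infty$, the translation parameters in each of the sums move apart from one another. Hence $\|u\|_p\to\delta\|h\|_p$, and the upper limit of the norm of the right-hand side is at most
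$$
\delta^{-1}n^{\frac1p-\frac1{p'}}\|f\|_p+n^{\frac2p-1}\|h\|_p.
$$
This is less than $\epsilon$ for large $n$. Since $\delta$ is arbitrary, the proof is complete.
\end{proof}

From Theorem~\ref{thm-rank} and Proposition~\ref{prop-large}, we obtain the exact range of exponents.

\begin{corollary}
Let $1<p<+\infty$ and $d\in\mathbb{N}$. The following are equivalent.
\begin{enumerate}[label=\rm{(\roman*)}]
\item Every invariant subspace of $L_p(\mathbb{R}^d)$ is generated by one function.
\item Every invariant subspace of $L_p(\mathbb{R}^d)$ is generated by finitely many functions.
\item $p\ge2$.
\end{enumerate}
\end{corollary}

\subsection{The unilateral shift.}\label{sec-shift}

We turn to Problem~\ref{problem-index}. Recall that $Uh=e_1*h$ for $h\in\ell_p(\mathbb{N}_0)$. The last part of the next theorem is an analogue of the universality of the Bergman shift found in \cite{ABFP}.

\begin{theorem}\label{thm-shift}
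Let $1<p<2$. The shift $U$ on $\ell_p(\mathbb{N}_0)$ has the following properties.
\begin{enumerate}[label=\rm{(\roman*)}]
\item\label{shift-i} It has closed invariant subspaces of every index $N\in\mathbb{N}\cup\{\infty\}$.
\item\label{shift-ii} It has two nonzero closed invariant subspaces whose intersection is $\{0\}$.
\item\label{shift-iii} It has a closed invariant subspace $M$ such that, for every bounded operator $B$ on $\ell_p$ with $\|B\|<1$, there is a bounded surjection $\pi:M\to\ell_p$ with $\pi U=B\pi$. Consequently, $Y\mapsto\pi^{-1}(Y)$ is an order isomorphism from the closed $B$-invariant subspaces onto the closed $U$-invariant subspaces that lie between $\ker\pi$ and $M$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\{f_k,g_k\}_{k\in\mathbb{N}}$ from Theorem~\ref{thm-core}, with $\epsilon=1$ and $m_k=1$. For $N\in\mathbb{N}\cup\{\infty\}$, let
$$
M_N=\overline{\left[U^nf_k:n\in\mathbb{N}_0,\ k\in\mathbb{N},\ k\le N\right]}.
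$$

\ref{shift-i}: The bounded functional $h\mapsto(h*g_l)(0)$ vanishes on $UM_N$ and takes the value $\delta_{kl}$ at $f_k$. So the vectors $f_k$ with $k\le N$ are linearly independent modulo $UM_N$. If $N$ is finite, $UM_N+[f_1,\dots,f_N]$ is closed, because $U$ is an isometry, and it is dense in $M_N$. Hence the index of $M_N$ is $N$ in all cases.

\ref{shift-ii}: Let $F_1$ and $F_2$ be as in Corollary~\ref{cor-lower}, and suppose that $h$ lies in both of the closed $U$-invariant subspaces that they generate. Then $c_n*F_1\to h$ and $c_n'*F_2\to h$ in $\ell_p$, for some finitely supported $c_n$ and $c_n'$. Applying \eqref{eq-lower} to the difference, we get $\|c_n\|_2\to0$. Thus $\|c_n*F_1\|_\infty\le\|c_n\|_2\|F_1\|_2\to0$, and $h=0$.

\ref{shift-iii}: Let $M=M_\infty$. For $n\in\mathbb{N}_0$ and $h\in M$, put $\Theta_nh=\big((h*g_k)(n)\big)_{k\in\mathbb{N}}$. By Theorem~\ref{thm-core}\ref{core-b}, for every finite sequence of scalars $\beta=(\beta_k)_k$ we have
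$$
\Big|\sum_k\beta_k(h*g_k)(n)\Big|\le\|h\|_p\Big\|\sum_k\beta_kg_k\Big\|_{p'}\le2\|h\|_p\|\beta\|_{p'}.
$$
So $\Theta_n:M\to\ell_p$ has norm at most $2$, and $\pi=\sum_{n\ge0}B^n\Theta_n$ is bounded. If $\{e^{(k)}\}_{k\in\mathbb{N}}$ is the unit vector basis of $\ell_p$, then $\pi(U^nf_k)=B^ne^{(k)}$. Therefore $\pi U=B\pi$ on $M$. Given $\alpha\in\ell_p$, the series $\sum_k\alpha_kf_k$ converges by Theorem~\ref{thm-core}\ref{core-b}, and $\pi$ maps its sum to $\alpha$. Hence $\pi$ is onto. It induces an isomorphism of $M/\ker\pi$ onto $\ell_p$ that carries the action of $U$ to that of $B$, which gives the last assertion.
\end{proof}

\subsection{Factorization in $A_p(\mathbb{R}^d)$.}\label{sec-fact}

For $1<p<+\infty$, the Fig\`a-Talamanca--Herz algebra $A_p(\mathbb{R}^d)$ consists of the functions $u=\sum_kx_k*y_k$ with $x_k\in L_p(\mathbb{R}^d)$, $y_k\in L_{p'}(\mathbb{R}^d)$ and $\sum_k\|x_k\|_p\|y_k\|_{p'}<+\infty$. The norm of $u$ is the infimum of these sums \cite{FT}. For $p=2$ one term is always enough, but the four convolutions $u_{ij}=\Phi_i*\Gamma_j$, $1\le i,j\le2$, of functions in $L_2(\mathbb{R}^d)$ are tied by the relation $\widehat u_{11}\widehat u_{22}=\widehat u_{12}\widehat u_{21}$. For the other exponents there is no relation at all.

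\begin{theorem}\label{thm-fact}
Let $1<p<+\infty$, $p\ne2$, and let $\{u_{ij}\}_{i,j\in\mathbb{N}}\subseteq A_p(\mathbb{R}^d)$. There are $\{\Phi_i\}_{i\in\mathbb{N}}\subset L_p(\mathbb{R}^d)$ and $\{\Gamma_j\}_{j\in\mathbb{N}}\subset L_{p'}(\mathbb{R}^d)$ such that
$$
\Phi_i*\Gamma_j=u_{ij}\qquad\text{for all } i,j\in\mathbb{N}.
$$
Moreover, given $u\in A_p(\mathbb{R}^d)$ and $\delta>0$, we can write $u=\Phi*\Gamma$ with $\|\Phi\|_p\|\Gamma\|_{p'}\le(1+\delta)\|u\|_{A_p}$.
\end{theorem}

\begin{proof}
The statement is symmetric in $p$ and $p'$, so we assume that $p<2$. Fix $0<\epsilon\le1$. Every function in $L_r(\mathbb{R}^d)$, $1\le r<+\infty$, is the sum of a series of compactly supported functions, in which the sum of the norms is as close as we wish to its own norm. Thus, there are pairwise disjoint sets $\Delta_{ij}\subseteq\mathbb{N}$, and nonzero compactly supported functions $x_k$ and $y_k$, such that
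$$
u_{ij}=\sum_{k\in\Delta_{ij}}x_k*y_k,\qquad \sum_{k\in\Delta_{ij}}t_k\le(1+\epsilon)\|u_{ij}\|_{A_p},\qquad\text{where } t_k=\|x_k\|_p\|y_k\|_{p'}.
$$
Given any numbers $\alpha_{ij}>0$, we can rescale so that $\|x_k\|_p=\alpha_{ij}t_k^{1/p}$ and $\|y_k\|_{p'}=\alpha_{ij}^{-1}t_k^{1/p'}$ for $k\in\Delta_{ij}$. For $j\ge i$, we take $\alpha_{ij}$ so small that $\sum_{k\in\Delta_{ij}}\|x_k\|_p^p\le2^{-j}$. For $j<i$, we take it so large that $\sum_{k\in\Delta_{ij}}\|y_k\|_{p'}^{p'}\le2^{-i}$. Then
\begin{equation}\label{eq-sums}
\sum_{j}\sum_{k\in\Delta_{ij}}\|x_k\|_p^p<+\infty\ \text{ for each } i,\qquad\sum_{i}\sum_{k\in\Delta_{ij}}\|y_k\|_{p'}^{p'}<+\infty\ \text{ for each } j.
\end{equation}

Choose $m_k$ so that every coset of $\mathbb{Z}v$ meets $\supp x_k\cup\supp y_k$ in at most $m_k$ points, and take $\{f_k,g_k\}_{k\in\mathbb{N}}$ from Theorem~\ref{thm-core}. By part \ref{core-b} of that theorem and \eqref{eq-fibers}, every finite sum satisfies
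$$
\Big\|\sum_kf_k\star x_k\Big\|_p\le(1+\epsilon)\Big(\sum_k\|x_k\|_p^p\Big)^{\frac1p},
$$
and the same holds for $g_k\star y_k$ with the exponent $p'$. By \eqref{eq-sums}, the series
$$
\Phi_i=\sum_j\sum_{k\in\Delta_{ij}}f_k\star x_k,\qquad\Gamma_j=\sum_i\sum_{k\in\Delta_{ij}}g_k\star y_k
$$
converge unconditionally in $L_p(\mathbb{R}^d)$ and $L_{p'}(\mathbb{R}^d)$, respectively. Since $|f_k|*|g_l|$ is bounded, and $|x_k|*|y_l|$ is bounded and compactly supported, Fubini's theorem gives
$$
(f_k\star x_k)*(g_l\star y_l)=(f_k*g_l)\star(x_k*y_l)=\delta_{kl}\,x_k*y_k.
$$
By the continuity of convolution, $\Phi_i*\Gamma_j=\sum_{k\in\Delta_{ij}}x_k*y_k=u_{ij}$.

For a single function $u=u_{11}$, we can take $\alpha_{11}=1$. Then $\|\Phi_1\|_p\|\Gamma_1\|_{p'}\le(1+\epsilon)^2\sum_kt_k\le(1+\epsilon)^3\|u\|_{A_p}$, which proves the last assertion.
\end{proof}

\subsection{Some related questions.}\label{sec-open}

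By Remark~\ref{rem-endpoints}, the functions $f_k$ of Theorem~\ref{thm-core} cannot be summable. So our method gives no information about integrable generators.

\begin{question}
Let $\frac43\le p<2$, and let $f,g\in L_1(\mathbb{R})\cap L_p(\mathbb{R})$. Is the subspace $X(f,g)$ of $L_p(\mathbb{R})$ generated by one function?
\end{question}

Our proof of \eqref{eq-lower} needs $q>p$, and we do not know what happens at the endpoint.

\begin{question}
Let $1<p<2$. Are there $F_1,F_2\in\ell_p(\mathbb{Z})$ for which \eqref{eq-lower} holds with $K=2$ and $q=p$?
\end{question}

Finally, one may ask for coordinate systems in the subspaces of Theorem~\ref{thm-rank} that use the least possible number of functions.

\begin{question}
Let $1<p<2$ and $N\in\mathbb{N}$. Does $X_N$ have a Schauder frame, or a Schauder basis, of translates of $N$ functions?
\end{question}

\end{document}
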